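# Quantitative spin-wave limits for spin systems with stable-like interactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Spin-wave theory predicts that the transverse fluctuations of a magnet with a broken continuous symmetry form a massless Gaussian field on large scales. The rigorous results known to us either give only orders of magnitude or require very low temperature. We prove the prediction throughout the ordered phase for the couplings $|x-y|^{-d-\alpha}$ on $\mathbb Z^d$, where $0<\alpha\le2$ and $\alpha<d$. The result covers every $O(N)$ model, more generally every compact symmetry group, and every ergodic Gibbs measure. The limit is an explicit fractional Gaussian field, and we give a rate of convergence. For the XY model we also find the pointwise asymptotics of the two-point function. In particular, for the nearest-neighbour XY model in $d\ge3$, the truncated two-point function is asymptotic to a positive multiple of $|x|^{2-d}$ whenever the spontaneous magnetization is positive.

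## 1. Introduction

We study the large-scale fluctuations of classical lattice spin systems in which a continuous symmetry is broken. Let $\mathcal K$ be a closed subgroup of $O(N)$ with Lie algebra $\mathfrak k$, and let $\rho$ be a $\mathcal K$-invariant probability measure on the unit sphere of $\mathbb R^N$. Unit vectors $S_x$, $x\in\mathbb Z^d$, interact through
$$
H_\Lambda(S)=-\sum_{\{x,y\}\cap\Lambda\ne\emptyset}J(x-y)\,S_x\cdot S_y,\qquad \Lambda\subset\mathbb Z^d\text{ finite}.
$$
The $O(N)$ model has $\mathcal K=O(N)$ and $\rho$ uniform. It is the XY model for $N=2$ and the Heisenberg model for $N=3$. Nematic and principal chiral models are further examples. We set $J(0)=0$ and consider two classes of couplings:

- **(L)** $J(z)=|z|^{-d-\alpha}$, with $0<\alpha\le2$ and $\alpha<d$;
- **(S)** $d\ge3$, and either $J(z)=\mathbf 1_{\{|z|=1\}}$ or $J(z)=|z|^{-d-\alpha}$ with $\alpha>2$.

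Fix $\beta>0$. Let $\gamma_\Lambda(\cdot\,|\,\omega)$ be the law of the configuration that equals $\omega$ off $\Lambda$ and has density proportional to $e^{-\beta H_\Lambda}$ with respect to $\rho^{\otimes\Lambda}$. A probability measure $\mu$ is a *Gibbs measure* if $\mu\gamma_\Lambda=\mu$ for all finite $\Lambda$.

Put $B_R=[-R,R]^d\cap\mathbb Z^d$. A translation invariant Gibbs measure *has magnetization* $m\in\mathbb R^N$ if $|B_R|^{-1}\sum_{x\in B_R}S_x\to m$ almost surely. Every ergodic Gibbs measure has a magnetization, and for large $\beta$ it is never zero (Lemma 2.3). The transverse, or Goldstone, directions form the space
$$
V=\{Am:\ A\in\mathfrak k\}.
$$
For the $O(N)$ model with $m\neq0$, this is $m^\perp$.

We write $\hat f(k)=\sum_xf(x)e^{-ik\cdot x}$ for $k\in\mathbb T^d=[-\pi,\pi]^d$, and use the same convention on $\mathbb R^d$. Integrals over momenta include the factor $(2\pi)^{-d}$. Set
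$$
\psi(k)=\sum_zJ(z)(1-\cos k\cdot z),\qquad G_v(z)=\mathrm{Cov}_\mu(v\cdot S_0,\,v\cdot S_z).
$$

Under (L) we use the following constants.

- If $\alpha<2$, let $a=\int_{\mathbb R^d}(1-\cos z_1)|z|^{-d-\alpha}dz$ and $\ell(\varepsilon)=1$. Fix $\theta\in(0,2-\alpha]$ with $\theta<\min\{d-\alpha,d/2\}$.
- If $\alpha=2$, let $a=|\mathbb S^{d-1}|/(2d)$, $\ell(\varepsilon)=\log(e+1/\varepsilon)$ and $\theta=0$.

In both cases put $r(\varepsilon)=\varepsilon^\theta/\ell(\varepsilon)$. For a Schwartz function $f:\mathbb R^d\to V$, define
$$
\Phi_\varepsilon(f)=\varepsilon^{(d+\alpha)/2}\ell(\varepsilon)^{1/2}\sum_x(S_x-m)\cdot f(\varepsilon x),\qquad
\bar Q(f)=\frac1{\beta a}\int_{\mathbb R^d}\frac{|\hat f(\xi)|^2}{|\xi|^\alpha}\,d\xi .
$$
Our main result identifies the limit of $\Phi_\varepsilon$.

**Theorem 1.1.** *Assume* (L), *and let $\mu$ be a Gibbs measure with magnetization $m$.*

(1) *For every Schwartz function $f:\mathbb R^d\to V$ there is $C>0$ such that, for all $t\in\mathbb R$ and $\varepsilon\in(0,1)$,*
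$$
\Big|\log\mu\big(e^{t\Phi_\varepsilon(f)}\big)-\frac{t^2}2\bar Q(f)\Big|\le C\big(t^2r(\varepsilon)+t^4\varepsilon^{d-\alpha}\big).\tag{1.1}
$$
*Hence the finite-dimensional distributions and all moments of $\Phi_\varepsilon$ converge to those of the centred Gaussian field with variance $\bar Q$.*

(2) *There is $C>0$ such that, for every unit vector $v\in V$ and a.e. $k\in\mathbb T^d$,*
$$
1-Cr(|k|)\le\beta\,\psi(k)\,\hat G_v(k)\le1.\tag{1.2}
$$

The limit consists of $\dim V$ independent fractional Gaussian fields, which are Gaussian free fields when $\alpha=2$. Their covariance depends on neither $m$ nor the choice of $\mu$. By (1.2), the infrared bound is asymptotically an equality.

For the XY model we can also control the two-point function at each point. Write $S_x=(S^1_x,S^2_x)=(\cos\vartheta_x,\sin\vartheta_x)$. Let $\mu^+$ be the infinite-volume limit with boundary condition $\vartheta\equiv0$, and put $m^*=\mu^+(S^1_0)$. Let $G_i(z)=\mathrm{Cov}_{\mu^+}(S_0^i,S_z^i)$, so that $\mu^+(S_0\cdot S_x)=(m^*)^2+G_1(x)+G_2(x)$.

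**Theorem 1.2.** *Consider the XY model under* (L) *with $\alpha<2$. For every $\beta$ with $m^*>0$,*
$$
\lim_{|x|\to\infty}|x|^{d-\alpha}G_2(x)=\frac{c_{d,\alpha}}\beta,\qquad c_{d,\alpha}=\frac{\alpha\sin(\pi\alpha/2)}{2\pi^{d+1}}\,\Gamma\Big(\frac{d-\alpha}2\Big)\Gamma\Big(\frac{d+\alpha}2\Big).
$$
*For Lebesgue-almost every such $\beta$, also $G_1(x)=o(|x|^{\alpha-d})$.*

For example, the dipolar coupling $|z|^{-3}$ on $\mathbb Z^2$ gives $G_2(x)\sim(4\pi^2\beta|x|)^{-1}$. Short-range couplings have a similar asymptotic formula, but the constant is no longer explicit.

**Theorem 1.3.** *Consider the XY model under* (S). *For every $\beta$ with $m^*>0$ there are $A_1\ge0$ and $A_2>0$ such that $|x|^{d-2}G_i(x)\to A_i$ as $|x|\to\infty$. In particular,*
$$
\mu^+(S_0\cdot S_x)=(m^*)^2+(A_1+A_2+o(1))\,|x|^{2-d}.
$$

The Gaussian spin-wave picture goes back to Bloch and Dyson; see [NW, DW] for its formulation as a conjecture. Low-temperature order was proved in [FSS] for nearest-neighbour couplings and in [KP, FILS] for long-range ones. Infrared bounds and Mermin's inequality [Me] determine $\hat G_v$ up to constant factors, and [BFLLS] gives real-space bounds for the XY model.

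Exact two-point asymptotics are known for short-range models at sufficiently low temperature. They are due to Balaban and O'Carroll [BO] for an $N$-vector model with quartic potential, and to Dario and Wu [DW] for the Villain model. Newman and Wu [NW] obtain a Gaussian limit for the XY model when the temperature tends to zero with the mesh. For long-range couplings, physicists have long predicted that the term $|k|^\alpha$ is not renormalized [Sa]. Garban [Ga] proved a statement of this kind for the discrete Gaussian chain at high temperature. *We know of no earlier scaling limit for the models* (L), *and of no exact asymptotics valid in the whole ordered phase under either* (L) *or* (S).

Three comments explain the proofs and their limits.

1. The idea behind Theorem 1.1 comes from the periodic homogenization of stable-like operators by Chen, Chen, Kumagai and Wang [CCKW, Section 2.3]. There an oscillating kernel $K(x,y)|x-y|^{-d-\alpha}$ is averaged in the jump variable. The effective coefficient is the plain mean of $K$, and short jumps contribute only to the error. See [KNW] for later work, and [BD, CGW] for random conductances with $\alpha=2$. Here the cost of a slow rotation of the spins is a stable-like form with coefficient $\mu(S_x\otimes S_y)$, whose mean over long jumps is $m\otimes m$. Averaging makes the Mermin–Wagner lower bound agree with Gaussian domination to leading order.

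2. Gaussian domination is classically proved on tori. Lemma 2.2 extends it to every translation invariant Gibbs measure, so no uniqueness theorem is needed. A related transfer for chessboard estimates appears in [BK].

3. Under (S), short jumps contribute at leading order, and the rotation argument gives only $A_2>0$. The rest of Theorem 1.3 uses a different mechanism, based on the spectral representations in [AD, Section 5] and analytic continuation in a rotation angle. Such continuation is an old tool in field theory. We also recall it being combined with lattice reflections to study critical two-point functions, though we cannot supply a reference, and we claim no novelty for it. We do not prove a Gaussian limit under (S), or that $A_1=0$. All three theorems rely on reflection positivity of $J$.

Section 2 contains the Gaussian domination and averaging estimates, followed by the facts needed for the XY model. The theorems are proved in Section 3.

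## 2. Preliminaries

Unless stated otherwise, $J$ satisfies (L) or (S). Constants $c,C$ may change from line to line. For vector-valued functions let $\langle f,g\rangle=\sum_xf(x)\cdot g(x)$ and
$$
\mathcal Lg(x)=\sum_yJ(y-x)(g(y)-g(x)),\qquad \mathcal E(g,g')=\frac12\sum_{x,y}J(x-y)(g(x)-g(y))\cdot(g'(x)-g'(y)).
$$
Then $\mathcal E(g):=\mathcal E(g,g)=\int\psi|\hat g|^2dk$.

### 2.1. The symbol and Gaussian domination

**Lemma 2.1.** *Under* (L), *on $\mathbb T^d$,*
$$
\psi(k)=a|k|^\alpha\ell(|k|)+O(|k|^2),\qquad \psi(k)\asymp|k|^\alpha\ell(|k|).
$$
*Under* (S), $\psi(k)\asymp|k|^2$. *In both cases $1/\psi$ is integrable.*

*Proof.* The case (S) is immediate. Under (L), let $w$ be a smooth radial function that vanishes near $0$ and equals $|z|^{-d-\alpha}$ for $|z|\ge1$. Away from the origin, $\hat w$ is smooth, and it decays rapidly together with its derivatives. Poisson summation and evenness give
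$$
\psi(k)=\int(1-\cos k\cdot z)\,w(z)\,dz+O(|k|^2).
$$
For $\alpha<2$ the integral is $a|k|^\alpha+O(|k|^2)$, by scaling. For $\alpha=2$, splitting at $|z|=1/|k|$ gives $a|k|^2\log(1/|k|)+O(|k|^2)$. Finally, $\psi$ is continuous and positive on $\mathbb T^d\setminus\{0\}$. ∎

For a Schwartz function $f$, put $F_\varepsilon(\xi)=\varepsilon^d\sum_xf(\varepsilon x)e^{-i\varepsilon\xi\cdot x}$. Poisson summation also gives, for every $p$,
$$
|F_\varepsilon(\xi)-\hat f(\xi)|\le C\varepsilon^2,\qquad |F_\varepsilon(\xi)|\le C_p(1+|\xi|)^{-p},\qquad \xi\in\varepsilon^{-1}\mathbb T^d.\tag{2.1}
$$

The power-law couplings are reflection positive in every hyperplane. Indeed, for a unit vector $n$ and $z\cdot n>0$,
$$
|z|^{-d-\alpha}=c\int_{n^\perp}\int_{|p|}^\infty e^{-\lambda z\cdot n+ip\cdot z}(\lambda^2-|p|^2)^{\alpha/2}\,d\lambda\,dp.\tag{2.2}
$$
We use the following classical consequence, which also holds for nearest-neighbour couplings [FSS, FILS]; see [Bi, Section 5]. Let $L$ be even. Let $\mu_L$ and $\mathcal E_L$ be the Gibbs measure and the form on $(\mathbb Z/L\mathbb Z)^d$ with couplings $\sum_{j\in\mathbb Z^d}J(z+Lj)$. Then, for every $\mathbb R^N$-valued function $g$ on the torus,
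$$
\mu_L\big(e^{\beta\mathcal E_L(S,g)}\big)\le e^{\beta\mathcal E_L(g)/2}.\tag{2.3}
$$

**Lemma 2.2.** *For every translation invariant Gibbs measure $\mu$ and every $g\in\ell^1(\mathbb Z^d;\mathbb R^N)$,*
$$
\mu\big(e^{\beta\mathcal E(S,g)}\big)\le e^{\beta\mathcal E(g)/2}.
$$

*Proof.* Since $\mathcal L$ is bounded on $\ell^1$, we may assume that $g$ has finite support. Take $R$ with $\operatorname{supp}g\subset B_R$. Put
$$
F=\beta\mathcal E(S,g),\qquad b=\tfrac\beta2\mathcal E(g),\qquad Y_R=\log\gamma_{B_R}(e^F),\qquad Y=\log\mu(e^F\,|\,\mathcal T),
$$
where $\mathcal T$ is the tail $\sigma$-field. The variables $Y_R$ are uniformly bounded and converge to $Y$ almost surely, by backward martingale convergence. We show that $Y\le b$ almost surely.

Take an even integer $n>8R$ and a multiple $L$ of $n$. Let $\Lambda=\{0,\dots,L-1\}^d$, and let $I$ be the set of points of $\Lambda$ congruent to $(n/2,\dots,n/2)$ modulo $n$. Set
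$$
t_n=\sum_{|z|\ge n/2}J(z),\qquad \partial_L=\sum_{x\in\Lambda,\,y\notin\Lambda}J(x-y)=o(L^d).
$$
Fix $I'\subset I$ and put $g'=\sum_{x\in I'}g(\cdot-x)$. Then $\beta\mathcal E(S,g')=\sum_{x\in I'}\tau_xF$, where $\tau_x$ is the shift. The constants below depend on $g$ and $R$, but not on $n$, $L$ or $I'$.

Identify $\Lambda$ with the torus. For any boundary condition, $H_\Lambda$, $\mathcal E(S,g')$ and $\mathcal E(g')$ differ from their torus versions by at most $C\partial_L$. The boxes $x+B_R$, $x\in I$, are at mutual distance at least $n/2$, so $\frac\beta2\mathcal E(g')\le|I'|b+C|I|t_n$. By (2.3), every Gibbs measure $\nu$ therefore satisfies
$$
\log\nu\Big(\exp\sum_{x\in I'}\tau_xF\Big)\le|I'|b+C(|I|t_n+\partial_L).\tag{2.4}
$$

Let $D=\bigcup_{x\in I'}(x+B_R)$, and let $\sigma$ agree with $\omega$ off $D$. Let $\sigma^x$ equal $\sigma$ on $x+B_R$ and $\omega$ elsewhere. Then
$$
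H_D(\sigma)=\sum_{x\in I'}H_{x+B_R}(\sigma^x)+O(|I|t_n),\qquad \tau_xF(\sigma)=\tau_xF(\sigma^x)+O(t_n).
$$
Consequently,
$$
\gamma_D\Big(\exp\sum_{x\in I'}\tau_xF\,\Big|\,\omega\Big)\ge\exp\Big(\sum_{x\in I'}\tau_xY_R(\omega)-C|I|t_n\Big).
$$
Integrate against $\nu$, and apply Jensen's inequality and (2.4). This gives
$$
\sum_{x\in I'}\nu(\tau_xY_R-b)\le C(|I|t_n+\partial_L).\tag{2.5}
$$

The events $E_{I'}=\{\{x\in I:\tau_xY>b\}=I'\}$ belong to $\mathcal T$. So $\mu(\cdot\,|\,E_{I'})$ is a Gibbs measure whenever $\mu(E_{I'})>0$ [Ge, Chapter 7]. Apply (2.5) to it, multiply by $\mu(E_{I'})$, and sum over $I'$. Translation invariance yields
$$
\mu\big(\mathbf 1_{\{Y>b\}}(Y_R-b)\big)\le C(t_n+n^dL^{-d}\partial_L).
$$
Let $L\to\infty$, then $n\to\infty$, and then $R\to\infty$. We obtain $\mu((Y-b)_+)=0$. ∎

From now on $\mu$ has magnetization $m$. Put
$$
Q(f)=\frac1\beta\int\frac{|\hat f|^2}\psi\,dk,\qquad G_{ij}(z)=\mathrm{Cov}_\mu(S_0^i,S_z^j).
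$$
We will compare spectral measures as follows. If finite even measures on $\mathbb T^d$ satisfy $\int|\hat\varphi|^2d\sigma\le\int|\hat\varphi|^2d\sigma'$ for all finitely supported real $\varphi$, then $\sigma\le\sigma'$. This holds because the functions $|\hat\varphi|^2$ are uniformly dense among even nonnegative continuous functions.

**Lemma 2.3.** *For $f\in\ell^1(\mathbb Z^d;\mathbb R^N)$,*
$$
\log\mu\big(e^{\langle S-m,f\rangle}\big)\le\tfrac12Q(f).\tag{2.6}
$$
*For each unit vector $v$, $\hat G_v$ is a function with $0\le\hat G_v\le1/(\beta\psi)$. Likewise $|\hat G_{ij}|\le1/(\beta\psi)$. In particular, $|m|^2\ge1-N\beta^{-1}\int\psi^{-1}dk$.*

*Proof.* Apply Lemma 2.2 to $g_\lambda=\beta^{-1}(\lambda-\mathcal L)^{-1}f\in\ell^1$, where $\lambda>0$. We have
$$
\beta\mathcal E(g_\lambda)\le Q(f),\qquad \beta\mathcal E(S,g_\lambda)=\langle S-m,f\rangle-\langle S-m,\lambda\beta g_\lambda\rangle.
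$$
The Fourier transform of $\lambda\beta g_\lambda$ is $\lambda\hat f/(\lambda+\psi)$. It is bounded and tends to zero for $k\ne0$ as $\lambda\downarrow0$. The spectral measures of $S-m$ have no atom at $0$, because $\mu$ has magnetization $m$. So the last pairing tends to zero in $L^2(\mu)$. It is also uniformly bounded, and (2.6) follows.

Expanding (2.6) to second order gives $\mathrm{Var}\langle S,f\rangle\le Q(f)$, and hence the bound on $\hat G_v$. The bound on $\hat G_{ij}$ follows by Cauchy–Schwarz. Finally, $1-|m|^2=\sum_iG_{ii}(0)$. ∎

### 2.2. Averaging estimates for the cost of a rotation

Let $\eta(z)=\sum_{i,j}|G_{ij}(z)|$, a bounded even function. Define $\mathcal E_\eta$ and $\psi_\eta$ like $\mathcal E$ and $\psi$, with $\eta J$ in place of $J$. For matrix-valued functions, increments are measured in the operator norm. The form $\mathcal E_\eta$ will bound the error made in replacing $\mu(S_x\otimes S_y)$ by $m\otimes m$.

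**Lemma 2.4.** *Under* (L), $\psi_\eta(k)\le Cr(|k|)\,\psi(k)$ *on* $\mathbb T^d$.

*Proof.* Fix $\kappa$ with $\theta<\kappa<\min\{d-\alpha,d/2\}$, and let $R\ge1$. Split the Fourier integral for $G_{ij}$ at $|k|=1/R$, and use $|\hat G_{ij}|\le C|k|^{-\alpha}$. The low-frequency part is at most $CR^{\alpha-d}$ at every point. The squared $\ell^2$ norm of the high-frequency part is at most
$$
C\int_{\mathbb T^d\cap\{|k|>1/R\}}|k|^{-2\alpha}dk\le CR^{d-2\kappa}\int_{\mathbb T^d}|k|^{d-2\kappa-2\alpha}dk\le CR^{d-2\kappa}.
$$
By Cauchy–Schwarz, $\sum_{|z|\le R}\eta(z)\le CR^{d-\kappa}$. Now sum over dyadic jump lengths. Since $\alpha+\theta\le2$,
$$
\psi_\eta(k)\le C\sum_{j\ge0}2^{-j(\alpha+\kappa)}\min\{1,2^j|k|\}^2\le C|k|^{\alpha+\theta}\sum_{j\ge0}2^{-j(\kappa-\theta)}.
$$
Lemma 2.1 completes the proof. ∎

Let $U:\mathbb Z^d\to\mathcal K$ equal the identity outside a finite set, and write $(US)_x=U(x)S_x$. This rotation changes the energy by
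$$
W_U(S)=\frac12\sum_{x,y}J(x-y)\,S_x\cdot M(x,y)S_y,\qquad M(x,y)=I-U(x)^TU(y).
$$
Since $\rho$ is $\mathcal K$-invariant, a change of variables in $\gamma_\Lambda$ gives $\mu(e^F)=\mu(e^{F(US)-\beta W_U(S)})$ for bounded $F$. By Jensen's inequality,
$$
\log\mu(e^F)\ge\mu(F(US))-\beta\mu(W_U).\tag{2.7}
$$

**Lemma 2.5.** *With $u(x)=U(x)m-m$,*
$$
0\le\mu(W_U)-\tfrac12\mathcal E(u)\le\mathcal E_\eta(U).
$$

*Proof.* Denote the middle quantity by $e(U)$. Take $F=\beta\mathcal E(S,u)$ in (2.7), so that $\mu(F(US))=\beta\mathcal E(u)$. Lemma 2.2 gives $e(U)\ge0$.

Since $m\cdot M(x,y)m=\frac12|u(x)-u(y)|^2$,
$$
e(U)=\frac12\sum_{x,y}J(x-y)\sum_{i,j}M_{ij}(x,y)\,G_{ij}(y-x).
$$
Let $\check U(x)=U(-x)$. Because $G_{ij}(-z)=G_{ji}(z)$, the same formula with $M$ replaced by $M^T$ gives $e(\check U)$. Moreover,
$$
M+M^T=(U(x)-U(y))^T(U(x)-U(y)).
$$
Hence $e(U)+e(\check U)\le\mathcal E_\eta(U)$. The first step, applied to $\check U$, gives $e(\check U)\ge0$. ∎

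**Lemma 2.6.** *For $f\in\ell^1(\mathbb Z^d;V)$, define $g_f$ by $\hat g_f=\hat f/(\beta\psi)$. Then*
$$
0\le\tfrac12Q(f)-\log\mu\big(e^{\langle S-m,f\rangle}\big)\le C\big(\mathcal E_\eta(g_f)+\|g_f\|_\infty^2\,Q(f)\big),\tag{2.8}
$$
*with $C$ independent of $f$. Moreover, $\hat G_v\ge c/\psi$ for unit vectors $v\in V$.*

*Proof.* The first inequality is (2.6). Choose a linear map $v\mapsto A_v$ from $V$ to $\mathfrak k$ with $A_vm=v$, and put $\Xi(v)=e^{A_v}m-m-v$. The matrices $A_v$ are antisymmetric. Duhamel's formula therefore gives, for all $v,v'\in V$,
$$
\|e^{A_v}-e^{A_{v'}}\|\le C|v-v'|,\qquad |\Xi(v)-\Xi(v')|\le C(|v|+|v'|)|v-v'|.
$$
For finitely supported $g:\mathbb Z^d\to V$, take $U(x)=e^{A_{g(x)}}$. Then $u=g+\Xi(g)$ and $\mathcal E(\Xi(g))\le C\|g\|_\infty^2\mathcal E(g)$. By (2.7) and Lemma 2.5,
$$
\log\mu\big(e^{\langle S-m,f\rangle}\big)\ge\langle u,f\rangle-\tfrac\beta2\mathcal E(u)-C\mathcal E_\eta(g).\tag{2.9}
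$$
Since $\langle u,f\rangle=\beta\mathcal E(u,g_f)$ and $Q(f)=\beta\mathcal E(g_f)$, the right side equals
$$
\tfrac12Q(f)-\tfrac\beta2\mathcal E(u-g_f)-C\mathcal E_\eta(g).
$$
Let $\hat g\to\hat g_f$ in $L^2(\psi\,dk)$, which is possible by density of trigonometric polynomials. As $1/\psi$ is integrable, $g\to g_f$ uniformly. Also $\mathcal E_\eta\le C\mathcal E$. Passing to the limit proves (2.8).

For the last assertion, replace $(f,g)$ by $(tf,tg)$ in (2.9) and let $t\to0$. This gives $\frac12\mathrm{Var}\langle S,f\rangle\ge\langle g,f\rangle-C\mathcal E(g)$. Optimizing over $g$ yields $\mathrm{Var}\langle S,f\rangle\ge cQ(f)$. ∎

### 2.3. Correlation inequalities for the XY model

Write $\gamma^+_\Lambda=\gamma_\Lambda(\cdot\,|\,\vartheta\equiv0)$. We use two known inequalities.

- Under $\gamma^+_\Lambda$, the covariance of $\cos(\sum p_x\vartheta_x)$ and $\cos(\sum q_x\vartheta_x)$ is nonnegative, for all finitely supported integer-valued $p,q$ [Gi].
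- For every boundary condition $\omega$, $\gamma_\Lambda(S_0^1\,|\,\omega)\le\gamma^+_\Lambda(S_0^1)$ [MMP].

By the first, the expectations of these cosines decrease with $\Lambda$. The corresponding sines have mean zero. Thus $\mu^+$ exists, is a Gibbs measure, and is invariant under all lattice symmetries.

Let $\mathcal N$ be the set of vectors $\pm e_i$ and $\pm e_i\pm e_l$, $i\ne l$. A *mirror* is a hyperplane $\{x\cdot n=j|n|^2/2\}$ with $n\in\mathcal N$ and $j\in\mathbb Z$. Reflection in a mirror preserves $\mathbb Z^d$. We note that
$$
\text{for each }x\in\mathbb R^d\setminus\{0\}\text{, the set }\{n\in\mathcal N:n\cdot x>0\}\text{ contains a basis of }\mathbb Z^d.\tag{2.10}
$$
For instance, if $x_1>0$, take $e_1$ and one of $e_1\pm e_l$ for each $l\ge2$.

Part (3) of the next lemma is a componentwise form of the Messager–Miracle-Solé inequality [MM].

**Lemma 2.7.** (1) *The measure $\mu^+$ has magnetization $(m^*,0)$.*

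(2) *If $\Theta$ is the reflection in a mirror and $F$ is a bounded real local function of the spins in one closed half-space, then $\mu^+(F\,\Theta F)\ge0$.*

(3) *For $i=1,2$, $n\in\mathcal N$ and $z\cdot n\ge0$, we have $G_i(z+n)\le G_i(z)$.*

*Proof.* (1) By the second inequality above and rotation invariance, $\nu(v\cdot S_0)\le m^*$ for every Gibbs measure $\nu$ and every unit vector $v$. Let $\bar S$ be the almost sure limit of the block averages under $\mu^+$. The event $\{v\cdot\bar S>m^*\}$ is a shift invariant tail event. If it had positive probability, conditioning on it would contradict this bound. So $|\bar S|\le m^*$ almost surely. Since $\mu^+(\bar S)=(m^*,0)$, the claim follows.

(2) Take $\Lambda$ symmetric under $\Theta$, and condition on the spins in the mirror. The coupling $J(x-\Theta y)$ between the two sides is a positive semidefinite kernel. This follows from (2.2), and is immediate for nearest neighbours. Expanding the exponential of this interaction expresses $\gamma_\Lambda^+(F\,\Theta F)$ as a sum of squares. Let $\Lambda\uparrow\mathbb Z^d$.

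(3) Again take $\Lambda$ symmetric. For $x$ strictly on one side, substitute $\vartheta_x=s_x+t_x$ and $\vartheta_{\Theta x}=s_x-t_x$, with $s_x,t_x$ independent and uniform. For $x$ in the mirror, put $\vartheta_x=s_x$.

For distinct $x,y$ on the chosen side, write $J=J(x-y)$ and $J'=J(x-\Theta y)$, so that $J\ge J'$. The four corresponding terms of $-H_\Lambda$ sum to
$$
2\cos(s_x-s_y)\big[(J+J')\cos t_x\cos t_y+(J-J')\sin t_x\sin t_y\big].
$$
The remaining terms are nonnegative multiples of
$$
2\cos^2t_x-1,\quad \cos(s_x-s_y)\cos t_x,\quad \cos(s_x-s_y),\quad \cos s_x\cos t_x,\quad \cos s_x .
$$
Up to an additive constant, $-H_\Lambda$ is therefore a polynomial with nonnegative coefficients in the sines and cosines of the new variables. Every monomial in these has a nonnegative integral. Also
$$
S^1_x-S^1_{\Theta x}=-2\sin s_x\sin t_x,\qquad S^2_x-S^2_{\Theta x}=2\cos s_x\sin t_x.
$$
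It follows that $\gamma_\Lambda^+\big((S^i_x-S^i_{\Theta x})(S^i_y-S^i_{\Theta y})\big)\ge0$. In the limit this reads $G_i(y-x)\ge G_i(\Theta y-x)$. Take $x=0$, $y=z$, and the mirror that exchanges $z$ and $z+n$. ∎

**Lemma 2.8.** *Let $G\in\{G_1,G_2\}$ and $0<s<d$. Suppose that, for all $\varphi\in C_c^\infty(\mathbb R^d)$,*
$$
\lim_{\varepsilon\to0}\varepsilon^s\sum_zG(z)\varphi(\varepsilon z)=A\int|y|^{s-d}\varphi(y)\,dy.\tag{2.11}
$$
*Then $|z|^{d-s}G(z)\to A$. Moreover, if $|k|^s\hat G(k)$ is bounded and tends to $A'$ as $k\to0$, outside a null set, then* (2.11) *holds with*
$$
A=A'\,\frac{\Gamma((d-s)/2)}{2^s\pi^{d/2}\Gamma(s/2)}.
$$

*Proof.* The last assertion follows from Parseval's identity, (2.1), dominated convergence and the formula for the Riesz kernel.

For the first, let $\varepsilon_j=1/|z_j|\to0$. We may assume that $\varepsilon_jz_j\to x$. Choose a basis as in (2.10), and let $\Sigma$ be the cone it generates. Each lattice point of $\Sigma$ is a sum of basis vectors. By Lemma 2.7(3), there is $\delta>0$ such that $G(z')\le G(z)$ whenever $z'-z\in\Sigma$ and both $\varepsilon_jz$ and $\varepsilon_jz'$ are within $\delta$ of $x$.

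Take $\varphi\ge0$ of integral one, supported close to $x$ in the interior of $x+\Sigma$. Then (2.11) gives
$$
\liminf_j\varepsilon_j^{s-d}G(z_j)\ge A\int|y|^{s-d}\varphi(y)\,dy.
$$
Using $x-\Sigma$ gives the corresponding upper bound. Now shrink the support of $\varphi$ to $x$. ∎

## 3. Quantitative spin-wave limits

**Proof of Theorem 1.1.** (1) Put $f_\varepsilon(x)=\varepsilon^{(d+\alpha)/2}\ell(\varepsilon)^{1/2}f(\varepsilon x)$, so that $\Phi_\varepsilon(f)=\langle S-m,f_\varepsilon\rangle$. Define
$$
p_\varepsilon(\xi)=\frac{\varepsilon^\alpha\ell(\varepsilon)}{\psi(\varepsilon\xi)},\qquad w(\xi)=|\xi|^{-\alpha}(1+|\xi|)^2\big(1+\big|\log|\xi|\big|\big)^2.
$$
We have $|\ell(\varepsilon|\xi|)-\ell(\varepsilon)|\le|\log|\xi||$ and $\ell\ge1$. Lemmas 2.1 and 2.4 therefore give, on $\varepsilon^{-1}\mathbb T^d$,
$$
p_\varepsilon\le Cw,\qquad \Big|p_\varepsilon(\xi)-\frac1{a|\xi|^\alpha}\Big|+p_\varepsilon(\xi)\frac{\psi_\eta(\varepsilon\xi)}{\psi(\varepsilon\xi)}\le Cr(\varepsilon)\,w(\xi).
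$$
The function $w$ is locally integrable, because $\alpha<d$, and has polynomial growth. Substitute $k=\varepsilon\xi$ and use (2.1). With integrals over $\varepsilon^{-1}\mathbb T^d$,
$$
\begin{aligned}
Q(f_\varepsilon)&=\beta^{-1}\int|F_\varepsilon|^2p_\varepsilon\,d\xi=\bar Q(f)+O(r(\varepsilon)),\\
\mathcal E_\eta(g_{f_\varepsilon})&=\beta^{-2}\int|F_\varepsilon|^2p_\varepsilon\,\frac{\psi_\eta(\varepsilon\xi)}{\psi(\varepsilon\xi)}\,d\xi\le Cr(\varepsilon),\\
\|g_{f_\varepsilon}\|_\infty&\le\beta^{-1}\varepsilon^{(d-\alpha)/2}\ell(\varepsilon)^{-1/2}\int|F_\varepsilon|\,p_\varepsilon\,d\xi\le C\varepsilon^{(d-\alpha)/2}.
\end{aligned}
$$
Applying (2.8) to $tf_\varepsilon$ proves (1.1). Convergence of the Laplace transforms for all real $t$ implies convergence in law and of moments. Joint convergence follows by linearity in $f$.

(2) Apply (2.8) to $t\varphi v$, with $\varphi$ real and finitely supported. Divide by $t^2$ and let $t\to0$. This gives
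$$
0\le\int|\hat\varphi|^2\Big(\frac1{\beta\psi}-\hat G_v\Big)dk\le C\int|\hat\varphi|^2\frac{\psi_\eta}{\psi^2}\,dk.
$$
Hence $0\le1-\beta\psi\hat G_v\le C\psi_\eta/\psi$ almost everywhere. Lemma 2.4 gives (1.2). ∎

**Proof of Theorem 1.2.** By Lemma 2.7(1), Theorem 1.1 applies to $\mu^+$ with $v=(0,1)$. Thus $|k|^\alpha\hat G_2(k)$ is bounded and tends to $1/(\beta a)$. The first assertion follows from Lemma 2.8 and the standard value
$$
a^{-1}=\frac{\alpha2^{\alpha-1}\Gamma((d+\alpha)/2)}{\pi^{d/2}\Gamma(1-\alpha/2)}.
$$

For the second assertion, let $T(x,y)=\mathrm{Cov}_{\mu^+}(S_0^1,S_x\cdot S_y)$. In finite volume,
$$
\frac d{d\beta}\gamma^+_\Lambda(S_0^1)=\sum_{\{x,y\}}J(x-y)\,\mathrm{Cov}_{\gamma^+_\Lambda}(S_0^1,S_x\cdot S_y).
$$
All terms are nonnegative by Ginibre's inequality, and the left side has integral at most $1$ over $\beta\in(0,\infty)$. By Fatou's lemma,
$$
\sum_{x,y}J(x-y)\,T(x,y)<\infty\quad\text{for almost every }\beta.\tag{3.1}
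$$
Fix such a $\beta$ with $m^*>0$.

Let $m+D$ and $m+D'$ be the averages of $S$ over $B_R$ and $B_R+3Re_1$. For a unit vector $v$, the function $f=|B_R|^{-1}\mathbf 1_{B_R}v$ satisfies
$$
Q(f)\le C\int_{|k|\le1/R}|k|^{-\alpha}dk+CR^\alpha\|f\|_2^2\le CR^{\alpha-d}.
$$
By (2.6), $|D|$ and $|D'|$ therefore have third moments at most $CR^{3(\alpha-d)/2}$. Also $\mathrm{Cov}(D_1,D_1')\ge0$, since $G_1\ge0$. Hence
$$
\mathrm{Cov}\big(D_1,(m+D)\cdot(m+D')\big)\ge m^*\,\mathrm{Var}(D_1)-CR^{3(\alpha-d)/2}.
$$

The left side is an average of the numbers $T(x-x',y-x')$, with $x',x\in B_R$ and $y\in B_R+3Re_1$. For these points $R\le|x-y|\le CR$. So the left side is at most
$$
CR^{-2d}R^{d+\alpha}\sum_{|x-y|\ge R}J(x-y)\,T(x,y)=o(R^{\alpha-d}),
$$
by (3.1). It follows that $\mathrm{Var}(D_1)=o(R^{\alpha-d})$.

Since $G_1\ge0$, we get $\sum_{z\in B_R}G_1(z)\le CR^d\,\mathrm{Var}(D_1)=o(R^\alpha)$. Thus (2.11) holds for $G_1$ with $s=\alpha$ and $A=0$. Lemma 2.8 finishes the proof. ∎

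The remaining proof uses the classical cross theorem [JP] in the following form. Let $F$ be continuous on $\mathbb R^2$. Suppose that, for each fixed real value of either variable, $F$ extends holomorphically in the other variable to $\{|\operatorname{Im}\zeta|<b\}$, with modulus at most $M$. Then $F$ extends holomorphically to $\{|\operatorname{Im}\zeta_1|+|\operatorname{Im}\zeta_2|<b\}$, with modulus at most $M$.

**Proof of Theorem 1.3.** Fix $i\in\{1,2\}$ and write $G=G_i$. By Lemmas 2.3 and 2.7(1), $0\le\hat G(k)\le C|k|^{-2}$. By Lemma 2.6, $\hat G_2(k)\ge c|k|^{-2}$. In view of Lemma 2.8, it suffices to show that $|k|^2\hat G(k)$ has a limit at $0$, outside a null set. We do this in four steps.

**Step 1: spectral representation.** Fix $n\in\mathcal N$. For a finitely supported real function $\varphi$ on $n^\perp\cap\mathbb Z^d$, put
$$
X_j=\sum_y\varphi(y)\big(S^i_{y+jn}-\mu^+(S^i_0)\big),\qquad s_j=\mu^+(X_0X_j).
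$$
Apply Lemma 2.7(2) in the mirrors $\{x\cdot n=0\}$ and $\{x\cdot n=-|n|^2/2\}$. The matrices $(s_{j+l})_{j,l\ge0}$ and $(s_{j+l+1})_{j,l\ge0}$ are then positive semidefinite. Since $(s_j)$ is bounded and even, Stieltjes' moment theorem gives $s_j=\int_{[0,1]}\lambda^{|j|}\sigma(d\lambda)$ for a finite positive measure $\sigma$.

Write $k=p+tn/|n|^2$ with $p\perp n$. Put $D_n(p,t)=\hat G(k)$ if $|n|=1$, and $D_n(p,t)=\hat G(k)+\hat G(k+\pi n)$ otherwise. Up to a constant factor, $D_n$ is the Fourier transform of the restriction of $G$ to $\mathbb Zn+(n^\perp\cap\mathbb Z^d)$. Near $k=0$ it equals $\hat G(k)+O(1)$.

Up to a constant factor, the $s_j$ are the Fourier coefficients of $t\mapsto\int|\hat\varphi(p)|^2D_n(p,t)\,dp$, the integral being over a period cell. The function $D_n$ is even in $p$, and moment sequences on $[0,1]$ form a closed cone. Hence, for every nonnegative $\chi\in C_c(n^\perp)$ and a.e. $t$,
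$$
\int\chi(p)D_n(p,t)\,dp=\int_{[0,1)}\frac{1-\lambda^2}{(1-\lambda)^2+2\lambda(1-\cos t)}\,\sigma_\chi(d\lambda)\tag{3.2}
$$
with $\sigma_\chi\ge0$. There is no atom at $\lambda=1$, by the Riemann–Lebesgue lemma.

On $(0,\pi)$, each kernel in (3.2) is nonincreasing, while its product with $1-\cos t$ is nondecreasing. Thus, in the sense of distributions on $\{0<t<\pi\}$,
$$
-\frac2tD_n\le\partial_tD_n\le0,\qquad \partial_t\big((1-\cos t)D_n\big)\ge0.\tag{3.3}
$$

**Step 2: scaling limits.** Let $P_\varepsilon(k)=\varepsilon^2\hat G(\varepsilon k)$. By (3.3), on compact subsets of $\{k\cdot n>0\}$, the function $P_\varepsilon$ is within $O(\varepsilon^2)$ of a function that is Lipschitz in direction $n$, uniformly in $\varepsilon$. By (2.10), for each compact $K\subset\mathbb R^d\setminus\{0\}$ and all small $h$ and $\varepsilon$,
$$
\|P_\varepsilon(\cdot+h)-P_\varepsilon\|_{L^\infty(K)}\le C_K(|h|+\varepsilon^2).
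$$
Mollification and the Arzelà–Ascoli theorem show that every sequence $\varepsilon\to0$ has a subsequence along which $P_\varepsilon\to P$ in $L^\infty_{\rm loc}(\mathbb R^d\setminus\{0\})$. The limit $P$ is continuous, has the symmetries of the lattice, and satisfies $0\le P\le C|k|^{-2}$.

After rescaling, (3.2) is a positive mixture of functions $1/(b_0+b_1\zeta^2)$, with $b_0,b_1\ge0$ and $\zeta=2\varepsilon^{-1}\sin(\varepsilon t/2)$. For $\operatorname{Re}\zeta>0$,
$$
|b_0+b_1\zeta^2|\ge(b_0+b_1|\zeta|^2)\cos\arg\zeta .
$$
Apply Vitali's theorem as $\varepsilon\to0$, and again as $\chi$ concentrates at a point $p$. We find that $t\mapsto P(p+tn)$ extends holomorphically to $\operatorname{Re}t>0$, with
$$
|P(p+tn)|\le\frac{P(p+|t|n)}{\cos\arg t},\qquad p\perp n,\ n\in\mathcal N.\tag{3.4}
$$

**Step 3: every limit is radial.** Fix $k'\in\mathbb R^{d-2}$, and set $\Psi(z_1,z_2)=(z_1^2+z_2^2)P(z_1,z_2,k')$ for $z_1,z_2>0$. By (3.4), $\Psi$ extends in either variable to the sector $|\arg z|<b$, for any $b<\pi/2$, with bound $C/\cos b$. Apply the cross theorem in the variables $\log z_1$ and $\log z_2$. Then $\Psi$ extends to the region
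$$
\phi:=|\arg z_1|+|\arg z_2|<\pi/2,\qquad\text{with }|\Psi|\le C/\cos\phi .
$$

Fix $R>0$ and consider $h(\zeta)=P(R\cos\zeta,R\sin\zeta,k')$. For $\zeta=x+iy$ with $0<x<\pi/2$, the point $(R\cos\zeta,R\sin\zeta)$ lies in the region above. Indeed, direct computation gives $\phi<\pi/2$ and
$$
\tan\phi=\frac{\sinh2|y|}{\sin2x}.
$$
So $h$ extends holomorphically to this strip, and $|h(\zeta)|\le C_Re^{2|y|}$ for $\pi/8\le x\le3\pi/8$.

The same argument applies to the normals $e_1+e_2$ and $e_2-e_1$. It extends $h$ to $\pi/4<x<3\pi/4$, with the same bound for $3\pi/8\le x\le5\pi/8$. The two extensions agree on a real interval, and hence on their overlap.

Since $h$ has period $\pi/2$ on the real line, it is entire and satisfies $|h(\zeta)|\le C_Re^{2|y|}$ everywhere. Shifting the contour bounds its Fourier coefficient at $e^{4ij\zeta}$ by $C_Re^{(2-4|j|)|y|}$, for arbitrarily large $|y|$. Thus $h$ is constant. The same holds in every coordinate plane, so $P$ is radial.

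**Step 4: the limit is unique.** Let $P$ and $P'$ be limits along $(\varepsilon_j)$ and $(\varepsilon_j')$, and let $s,s'>0$. Passing to a subsequence of $(\varepsilon_j)$, we may assume that $\varepsilon_j/\varepsilon_j'\to0$. By (3.3) with $n=e_1$, the function $(1-\cos k_1)\hat G(k_1,p)$ is nondecreasing in $k_1\in(0,\pi)$. For $\delta>0$ and large $j$, its average over
$$
\{k_1\in\varepsilon_j[s,s+\delta],\ |p|\le\delta\varepsilon_j\}
$$
is therefore at most its average over
$$
\{k_1\in\varepsilon_j'[s',s'+\delta],\ |p|\le\delta\varepsilon_j\}.
$$
The convergence in Step 2 is in $L^\infty_{\rm loc}$, so we may pass to the limit in both averages. Letting $j\to\infty$ and then $\delta\to0$ gives
$$
s^2P(se_1)\le(s')^2P'(s'e_1).
$$
The two sides can be interchanged, so equality holds. Together with Step 3, this shows that every limit is $A'|k|^{-2}$, with one and the same $A'\ge0$. Hence $|k|^2\hat G(k)\to A'$ outside a null set, as required. ∎

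## References

[AD] M. Aizenman and H. Duminil-Copin, Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models, *Ann. of Math.* 194 (2021).

[BO] T. Balaban and M. O'Carroll, Low temperature properties for correlation functions in classical $N$-vector spin models, *Comm. Math. Phys.* 199 (1999).

[Bi] M. Biskup, Reflection positivity and phase transitions in lattice spin models, Lecture Notes in Math. 1970, Springer, 2009.

[BK] M. Biskup and R. Kot{e}cký, Forbidden gap argument for phase transitions proved by means of chessboard estimates, *Comm. Math. Phys.* 264 (2006).

[BD] A. Bou-Rabee and P. Dario, Quantitative homogenization for the critical long-range random conductance model, arXiv:2604.21143.

[BFLLS] J. Bricmont, J.-R. Fontaine, J. L. Lebowitz, E. H. Lieb and T. Spencer, Lattice systems with a continuous symmetry II: decay of correlations, *Comm. Math. Phys.* 78 (1981).

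[CCKW] X. Chen, Z.-Q. Chen, T. Kumagai and J. Wang, Quantitative periodic homogenization for symmetric non-local stable-like operators, arXiv preprint, September 2024.

[CGW] X. Chen, C. Gu and J. Wang, Quantitative stochastic homogenization for long-range random walks with critical jump index, arXiv:2604.21162.

[DW] P. Dario and W. Wu, Massless phases for the Villain model in $d\ge3$, *Astérisque* 447 (2024).

[FILS] J. Fröhlich, R. Israel, E. H. Lieb and B. Simon, Phase transitions and reflection positivity I, *Comm. Math. Phys.* 62 (1978).

[FSS] J. Fröhlich, B. Simon and T. Spencer, Infrared bounds, phase transitions and continuous symmetry breaking, *Comm. Math. Phys.* 50 (1976).

[Ga] C. Garban, Invisibility of the integers for the discrete Gaussian chain via a Caffarelli–Silvestre extension of the discrete fractional Laplacian, arXiv preprint, 2023.

[Ge] H.-O. Georgii, *Gibbs Measures and Phase Transitions*, 2nd ed., de Gruyter, 2011.

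[Gi] J. Ginibre, General formulation of Griffiths' inequalities, *Comm. Math. Phys.* 16 (1970).

[JP] M. Jarnicki and P. Pflug, *Separately Analytic Functions*, European Mathematical Society, 2011.

[KNW] K. Kim, S. Nowak and M. Weidner, Quantitative periodic homogenization and uniform regularity for nonlocal equations, arXiv:2610.37209.

[KP] H. Kunz and C.-E. Pfister, First order phase transition in the plane rotator ferromagnetic model in two dimensions, *Comm. Math. Phys.* 46 (1976).

[Me] N. D. Mermin, Absence of ordering in certain classical systems, *J. Math. Phys.* 8 (1967).

[MM] A. Messager and S. Miracle-Solé, Correlation functions and boundary conditions in the Ising ferromagnet, *J. Stat. Phys.* 17 (1977).

[MMP] A. Messager, S. Miracle-Solé and C.-E. Pfister, Correlation inequalities and uniqueness of the equilibrium state for the plane rotator ferromagnetic model, *Comm. Math. Phys.* 58 (1978).

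[NW] C. M. Newman and W. Wu, Gaussian fluctuations for the classical XY model, *Ann. Inst. Henri Poincaré Probab. Stat.* 54 (2018).

[Sa] J. Sak, Recursion relations and fixed points for ferromagnets with long-range interactions, *Phys. Rev. B* 8 (1973).
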